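\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sD}{\mathsf{D}}
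\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sj}{\mathsf{j}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\GK}{\mathrm{GK}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Failure of Fourier's law in disordered harmonic crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a harmonic crystal in dimension $d\ge2$ with i.i.d.\ masses and i.i.d.\ springs of arbitrary contrast. The crystal fills a slab of thickness $N$, whose two free faces are coupled to Langevin heat baths. We show that, with probability arbitrarily close to one, its thermal conductivity is at least of order $N^{1/(d+1)}$. Fourier's law thus fails for this model in every dimension, and the lower bound has the order predicted by Chaudhuri, Kundu, Roy, Dhar, Lebowitz and Spohn. We obtain the analogous bound for the Green--Kubo conductivity. The proof carries the analysis of fluctuations in stochastic homogenization due to Gu and Mourrat to complex energies close to the spectrum.

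\bigskip

\noindent\textsc{MSC 2020:} 82C70, 82C44, 35B27, 60H25.

\medskip

\noindent\textsc{Keywords:} heat conduction, harmonic crystal, quantitative homogenization, approximate Bloch waves.
\end{abstract}
\maketitle

\section{Heuristics}\label{s:heu}

This section explains where the exponent $1/(d+1)$ comes from. It is informal, and the proofs do not depend on it.

\subsection{The noise seen by a long wave}

Gu and Mourrat \cite{GM} describe the fluctuations of the operator $-\nabla\cdot a\nabla$ by means of a coarsened equation. On a scale $r\gg1$, the random field $a$ acts like $a_{\mathsf h}+W_r$, where $a_{\mathsf h}$ is the homogenized matrix and $W_r$ is a white noise averaged on scale $r$. However large the contrast of $a$, the coarsened medium is only weakly disordered, since $W_r$ has size $r^{-d/2}$.

Let us apply this to the wave equation $m\,\partial_t^2q=\nabla\cdot a\nabla q$. A wave of frequency $\omega\ll1$ probes the scale $r=\omega^{-1}$, on which the averaged mass also fluctuates by $r^{-d/2}$. During each period, the medium scatters a portion of the wave of relative amplitude $\omega^{d/2}$. If these amplitudes added up, the wave would be lost after $\omega^{-d/2}$ periods. But the wave keeps meeting fresh noise, so it is the scattered \emph{energies} that should add up. The wave should then last for $\omega^{-d}$ periods and travel a distance $\omega^{-d-1}$. This is Rayleigh's mean free path.

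\subsection{Counting the modes that cross a slab}

Modes with $\omega\ll N^{-1/(d+1)}$ should therefore cross a slab of thickness $N$. Their number per unit volume is of order $\omega^d$. Each carries an energy proportional to the temperature, at a speed of order one. If the baths couple well to these modes, the heat current per unit area is at least of order
\[
N^{-d/(d+1)}\gg N^{-1},
\]
whereas Fourier's law requires the order $N^{-1}$. It is essential here to add energies. Adding amplitudes gives the distance $\omega^{-1-d/2}$ and the current $N^{-2d/(d+2)}$, which is compatible with Fourier's law for every $d\ge2$.

\subsection{Towards a proof}

The rigorous form of the coarsened equation in \cite{GM} rests on the formula
\[
\frac{\partial G(x,y)}{\partial a_e}=-\nabla G(x,e)\,\nabla G(y,e)
\]
for the Green function. The variance of $G$ is a sum over edges of terms quadratic in this derivative, and annealed estimates give the size of each gradient. For waves, one factor is the wave that hits the edge $e$, and the other is the wave that $e$ radiates. Summing squares over $e$ amounts to adding energies.

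We use this mechanism at the complex energy $\omega^2+i\eta$, where $\omega/\eta$ is the time of travel. The Green function then extends over many wavelengths, and elliptic estimates no longer control it. Its size is given by the local density of states. We will bound the variance of $G$ by the square of this density, and the density in terms of the variance. The resulting quadratic inequality can be propagated until $\omega/\eta$ is a small multiple of $\omega^{-d-1}$.

\section{Introduction}

\subsection{Main result}

Fix $d\ge2$ and $\Lambda\ge1$, and let $\T=\prod_{j=1}^d\Z/N_j\Z$ be a discrete torus with $N_j\ge3$. Each site $x$ carries a mass $m(x)$, and each edge $(x,x+e_j)$ carries a spring of stiffness $a_j(x)$. We assume that all these variables are independent and take values in $[\Lambda^{-1},\Lambda]$, that the masses have a common law, and that the springs have a common law. Either law may be a Dirac mass. We write $\P$ and $\E$ for the law of the environment and its expectation, and set
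\[
\nabla_ju(x)=u(x+e_j)-u(x),\qquad H=\nabla^*a\nabla=\sum_{j=1}^d\nabla_j^*a_j\nabla_j.
\]

The \emph{slab} is obtained by deleting the edges from the face $\sR=\{x_1=N_1\}$ to the face $\sL=\{x_1=1\}$. It has two free faces and is periodic in the other directions. Let $H_0$ be the operator $H$ with these edges removed. Given $\gamma>0$ and temperatures $T_\sL\ne T_\sR$, the displacements $q$ and momenta $p$ evolve according to
\begin{equation}\label{e:dyn}
dq=\frac pm\,dt,\qquad
dp=-H_0q\,dt+\sum_{\sF\in\{\sL,\sR\}}\one_\sF\Big(-\gamma\frac pm\,dt+\sqrt{2\gamma T_\sF}\,d\mathsf B\Big),
\end{equation}
where $(\mathsf B_x)$ are independent Brownian motions. In every environment, the momenta and the gradient of $q$ in the slab have a unique stationary law (Lemma~\ref{l:ness}). Denoting averages under this law by $\la\cdot\ra_{\mathrm{ss}}$, the heat current and the \emph{conductivity} are
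\[
J=\sum_{x\in\sL}\frac{\gamma}{m(x)}\Big(T_\sL-\frac{\la p(x)^2\ra_{\mathrm{ss}}}{m(x)}\Big),\qquad
\kappa=\frac{N_1}{|\sL|}\,\frac{J}{T_\sL-T_\sR}.
\]
Fourier's law asserts that $\kappa$ has a finite positive limit as the slab grows.

\begin{thm}\label{t:main}
For every $\alpha>0$, there exist $c>0$ and $N_0<\infty$, depending only on $(d,\Lambda,\gamma,\alpha)$, such that if $N_1=N\ge N_0$ and $N_2,\dots,N_d\ge N$, then
\[
\P\big[\kappa\ge c\,N^{\frac1{d+1}}\big]\ge1-\alpha .
\]
\end{thm}

Since $\kappa\ge0$, it follows that $\E\kappa\ge c'N^{1/(d+1)}$, and that $\kappa\to\infty$ in probability.

The divergence is also visible without baths. Consider the dynamics $\dot q=p/m$, $\dot p=-Hq$ on the torus, with $(\nabla q,p)$ in Gibbs equilibrium at temperature one. The total energy current in the first direction is
\[
\mathcal J=-\frac12\sum_xa_1(x)\nabla_1q(x)\,\big(\dot q(x)+\dot q(x+e_1)\big).
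\]
The Green--Kubo conductivity at time $t$ is
\[
\kappa_\GK(t)=\frac1{2t|\T|}\operatorname{Var}\Big(\int_0^t\mathcal J(s)\,ds\Big),
\]
where the variance is taken under the Gibbs measure in a fixed environment.

\begin{thm}\label{t:GK}
For every $\alpha>0$, there exist $c>0$ and $t_0<\infty$, depending only on $(d,\Lambda,\alpha)$, such that if $t\ge t_0$ and $N_1,\dots,N_d\ge t$, then
\[
\P\big[\kappa_\GK(t)\ge c\,t^{\frac1{d+1}}\big]\ge1-\alpha .
\]
\end{thm}

\begin{rem}
For random masses, the prediction of \cite{CKRDLS} is that $\kappa$ has exact order $N^{1/(d+1)}$. We prove the lower bound, which settles the question of Fourier's law for \eqref{e:dyn}. We do not prove the matching upper bound, which would require estimates on transport at all frequencies. We also make no claim about pinned crystals or clamped faces, for which different behaviors are predicted in \cite{CKRDLS}.
\end{rem}

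Both theorems follow from the existence of many waves that survive for a time $N$. To a frequency $\omega>0$ and a function $u:\T\to\mathbb C$, we associate the \emph{state}
\begin{equation}\label{e:state}
\Psi=\big(\omega^{-1}\sqrt a\,\nabla u,\ -i\sqrt m\,u\big):\T\to\mathbb C^{d+1}.
\end{equation}
Let $N\le\min_jN_j$ be a positive real number. A family $(\omega_l,u_l)_{1\le l\le n}$, with states $\Psi_l$, is \emph{$(N,A,\vartheta,B)$-ballistic} if the following holds, with norms and inner products taken in $\ell^2$.
\begin{itemize}
\item[(B1)] For every $l$, we have $\|\Psi_l\|\le A$ and $\Im\la u_l,a_1\nabla_1u_l\ra\ge\omega_l/A$.
\item[(B2)] For every $l$, we have $\|(H-\omega_l^2m)u_l\|\le\vartheta\,\omega_l/N$.
\item[(B3)] For all scalars $(c_l)$, we have $\|\sum_lc_l\Psi_l\|^2\le B\sum_l|c_l|^2$.
\item[(B4)] We have $\sum_l\sum_{x\in\sL\cup\sR}|\Psi_l(x)|^2\le Bn/N_1$.
\end{itemize}
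The first proposition below is deterministic.

\begin{prop}\label{p:det}
For every $A\ge1$, there exists $\vartheta=\vartheta(d,\Lambda,A)>0$ with the following property. If an environment admits an $(N,A,\vartheta,B)$-ballistic family of size $n$, then
\[
\kappa_\GK(N)\ge c\,\frac{nN}{|\T|},\qquad\text{and, if $N_1=N$,}\qquad\kappa\ge c'\,\frac{nN}{|\T|}.
\]
Here $c>0$ depends only on $(A,B)$, and $c'>0$ only on $(d,\Lambda,\gamma,A,B)$.
\end{prop}

\begin{prop}\label{p:waves}
There exists $A=A(d,\Lambda)$ such that for all $\vartheta,\alpha>0$, there exist $B,N_0<\infty$ and $c>0$, depending only on $(d,\Lambda,\vartheta,\alpha)$, for which the following holds. If $N_0\le N\le\min_jN_j$, then with probability at least $1-\alpha$, there is an $(N,A,\vartheta,B)$-ballistic family of size $n\ge c\,N^{-d/(d+1)}|\T|$.
\end{prop}

Theorems~\ref{t:main} and~\ref{t:GK} are obtained by combining these two statements.

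\subsection{Context}

The ordered harmonic chain conducts heat ballistically \cite{RLL}. Whether disorder restores Fourier's law has been studied since the work of Casher and Lebowitz \cite{CL} and of Rubin and Greer \cite{RG}; see the reviews \cite{BLR,Dh}. In dimension one, the answer is negative. The current has order $N^{-1/2}$ with harmonic leads \cite{Ve}, and order $N^{-3/2}$ with Langevin baths and fixed ends \cite{AH}. These results use products of $2\times2$ transfer matrices. For $d\ge2$, simulations have been read both in favor of a finite conductivity \cite{Ya} and against it \cite{LD}. The exponents $2/3$ for $d=2$ and $3/4$ for $d=3$ for the decay of the current with free faces were derived in \cite{CKRDLS} from kinetic theory. We are not aware of an earlier proof that the conductivity diverges in any dimension $d\ge2$.

The closest rigorous results at arbitrary contrast concern the long-time homogenization of the wave equation. Benoit and Gloria \cite{BG} introduced approximate Bloch waves built from higher-order correctors. Their results were refined by Duerinckx, Gloria and Ruf \cite{DGR} and by Duerinckx and Gloria \cite{DG}. In our units, these works reach times of order at most $\omega^{-1-d/2}$. As explained in Section~\ref{s:heu}, this is too short to contradict Fourier's law. Times comparable to the mean free path have been reached in the limit of vanishing disorder, for random masses in \cite{LS} and for the Anderson model in \cite{SSW,BDH}, among others.

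Our main tool is the treatment of vertical derivatives in \cite{GM}, which builds on \cite{GO,MO}. We borrow several other ideas. Applying a Poincar\'e inequality to the resolvent close to the spectrum is one of the steps of Black, Drogin and Hern\'andez \cite{BDH}. They close their estimates with $\ell^p\to\ell^q$ bounds derived from the free operator. Here there is no free operator to perturb from, and we use translation invariance and an induction on moments instead. Lowering the imaginary part of the energy step by step is standard in random matrix theory \cite{EY}. Identity \eqref{e:entropy} is a linear version of the entropy production formula \cite{EPR}. The comparison of an open sample with a ring goes back to Thouless; see \cite{BJLP} for dimension one. The bound on $\kappa_\GK$ in Proposition~\ref{p:det} is a finite-time variant of Mazur's inequality \cite{Ma}.

\subsection{Organization of the paper}

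Section~\ref{s:setup} describes the steady state and the elliptic estimates that we need. Section~\ref{s:ingr} relates the variance of the Green function to the local density of states, in both directions. We combine these relations in Section~\ref{s:var}. Proposition~\ref{p:waves} is proved in Section~\ref{s:waves}, and Proposition~\ref{p:det} in Section~\ref{s:det}. The elliptic estimates are derived from known results in the appendix.

\section{Setup}\label{s:setup}

\subsection{Notation}
\begin{itemize}
\item Constants $C,c>0$ depend only on $(d,\Lambda)$ unless stated otherwise. All sides of $\T$ are at least $N$.
\item The inner product $\la\cdot,\cdot\ra$ of $\ell^2$ is antilinear in its first argument, and $\|\cdot\|$ is the associated norm. We write $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm and $\|X\|_p=\E[|X|^p]^{1/p}$.
\item The variables $\xi_y=(m(y),a_1(y),\dots,a_d(y))$ are i.i.d. A superscript $y$ means that $\xi_y$ has been replaced by an independent copy.
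\item The dual lattice is $\T^*\subseteq(-\pi,\pi]^d$. The plane waves $\chi_k(x)=|\T|^{-1/2}e^{ik\cdot x}$, $k\in\T^*$, form an orthonormal basis. We write $\hat k=k/|k|$.
\item We let $(\psi_\nu)$ be a basis such that $H\psi_\nu=\lambda_\nu m\psi_\nu$ and $\la\psi_\nu,m\psi_{\nu'}\ra=\one_{\nu=\nu'}$. Then $\lambda_\nu\ge0$, $\sum_\nu|\la\psi_\nu,f\ra|^2=\la f,m^{-1}f\ra$, and
\begin{equation}\label{e:spec}
(H-zm)^{-1}f=\sum_\nu\frac{\la\psi_\nu,f\ra}{\lambda_\nu-z}\,\psi_\nu .
\end{equation}
\end{itemize}

\subsection{The steady state}

We use the variable $w=(\sqrt a\,\nabla q,\ p/\sqrt m)$, in which the energy is $\frac12\|w\|^2$. Let $\cE$ be the space of all such pairs on the torus. Let $\cE_0$ be the corresponding space for the slab, where $\nabla q$ is only recorded on the remaining edges. On the torus, the dynamics is $\dot w=\cA w$, with the antisymmetric operator
\[
\cA(\sigma,v)=\big(\sqrt a\,\nabla(m^{-1/2}v),\ -m^{-1/2}\nabla^*(\sqrt a\,\sigma)\big).
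\]
Let $\cA_0$ be its analogue on $\cE_0$. For $\sF\in\{\sL,\sR\}$, let $\Pi_\sF(\sigma,v)=(0,\one_\sF v)$ and $\Gamma_\sF=\gamma m^{-1}\Pi_\sF$, and set $\Gamma=\Gamma_\sL+\Gamma_\sR$. Equation \eqref{e:dyn} becomes
\[
dw=(\cA_0-\Gamma)w\,dt+\sum_\sF(2T_\sF\Gamma_\sF)^{1/2}\,d\mathsf B.
\]

\begin{lem}\label{l:ness}
This equation has a unique stationary law. It is the centered Gaussian with covariance $T_\sL\Sigma+T_\sR(1-\Sigma)$, where $\Sigma$ is a symmetric operator on $\cE_0$ such that $0\le\Sigma\le1$ and
\begin{equation}\label{e:lyap}
\cA_0\Sigma-\Sigma\cA_0=\Gamma\Sigma+\Sigma\Gamma-2\Gamma_\sL .
\end{equation}
Moreover, the conductance $\sK=J/(T_\sL-T_\sR)$ satisfies
\begin{equation}\label{e:entropy}
\sK=\|\Gamma_\sL^{1/2}(1-\Sigma)\|_\HS^2+\|\Gamma_\sR^{1/2}\Sigma\|_\HS^2 .
\end{equation}
\end{lem}

\begin{proof}
Suppose that $(\cA_0-\Gamma)w=\lambda w$ with $\Re\lambda\ge0$ and $w=(\sigma,v)$. Pairing with $w$ gives $\Gamma w=0$. Hence $f=m^{-1/2}v$ vanishes on $\sL$ and solves $H_0f=-\lambda^2mf$. The equation on one layer determines $f$ on the next one, so $f=0$. Writing $\sigma=\sqrt a\nabla q$, we then get $H_0q=0$, so $\sigma=0$. All eigenvalues of $\cA_0-\Gamma$ thus have negative real part.

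The stationary law is therefore unique and Gaussian, with covariance $\sum_\sF T_\sF\Sigma_\sF$, where
\[
\Sigma_\sF=\int_0^\infty e^{t(\cA_0-\Gamma)}\,2\Gamma_\sF\,e^{t(\cA_0-\Gamma)^*}\,dt\ge0.
\]
The sum of the two integrands is $-\frac d{dt}\big(e^{t(\cA_0-\Gamma)}e^{t(\cA_0-\Gamma)^*}\big)$, so $\Sigma_\sL+\Sigma_\sR=1$. We set $\Sigma=\Sigma_\sL$, and \eqref{e:lyap} is its Lyapunov equation.

By definition of $J$, we have $\sK=\Tr\Gamma_\sL(1-\Sigma)$. Multiplying \eqref{e:lyap} by $\Sigma$ and taking the trace gives $\Tr\Sigma\Gamma\Sigma=\Tr\Gamma_\sL\Sigma$. The right side of \eqref{e:entropy} equals $\Tr\Gamma_\sL-2\Tr\Gamma_\sL\Sigma+\Tr\Sigma\Gamma\Sigma$, which is $\sK$.
\end{proof}

\subsection{Properties of the massive Green function}

The following estimate is our only input from quantitative homogenization. It is proved in the appendix.

\begin{prop}\label{p:green}
Let $10/N\le\omega\le1/10$ and $g=(H+\omega^2m)^{-1}$. Then $g(0,0)\le C/\omega$. Moreover, there exist a random variable $\cY\ge1$ and a deterministic function $\mathsf w\ge0$ such that for all $x\in\T$, $j\le d$ and $p\ge1$,
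\[
|g(x,e_j)-g(x,0)|\le\cY\,\mathsf w(x),\qquad
\|\cY\|_p\le Cp^C,\qquad
\sum_x\big(\mathsf w(x)+\mathsf w(x)^2\big)\le\frac C\omega .
\]
\end{prop}

\section{Approximate Bloch waves and vertical derivatives}\label{s:ingr}

In this section and the next one, $\delta\in(0,1/10]$ is a small constant, which is fixed in Lemma~\ref{l:bloch}. We assume that
\begin{equation}\label{e:stand}
\omega\le\delta,\qquad N\omega\ge\delta^{-1},\qquad0<\eta\le\omega^2,
\end{equation}
and we set $z=\omega^2+i\eta$ and $G=(H-zm)^{-1}$. The kernel of $G$ is symmetric, and $\|G\|\le\Lambda/\eta$. By translation invariance, $\E[G]\chi_k=\bar G(k)\chi_k$ for some $\bar G(k)\in\mathbb C$. We want to estimate
\[
V=\E\|(G-\E G)\one_0\|^2=\frac1{|\T|}\sum_kV_k,\qquad\text{where }V_k=\E\|(G-\E G)\chi_k\|^2.
\]
Let $\sD_yu=(\omega u(y),\nabla u(y))\in\mathbb C^{d+1}$, and define
\[
\rho_x=\omega^4\|G\one_x\|^2,\qquad
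K(x,y)=\omega^2|\sD_yG\one_x|^2,\qquad
S_y=\sum_xK(x,y).
\]
Up to normalization, $\rho_x$ is the local density of states at $x$, and $S_y\ge\rho_y$ is its analogue including gradients. By \eqref{e:spec} and the symmetry of $G$, for $\eta\le\eta'$ we have
\begin{equation}\label{e:mono}
\rho_x(\eta)\le C(\eta'/\eta)^2\rho_x(\eta'),\qquad S_y(\eta)\le C(\eta'/\eta)^2S_y(\eta').
\end{equation}

\subsection{Approximate Bloch waves}

For $0<s\le\delta\omega^2$, we call $u$ a \emph{$(k,\omega,s)$-wave} if
\[
\|u-\chi_k\|\le\delta\qquad\text{and}\qquad\|(H-\omega^2m)u\|\le s.
\]
We use this notion in a fixed environment, and also \emph{in the mean}. In the latter case $u$ is random, and norms and inner products are those of $L^2(\P;\ell^2)$. The next lemma and its proof apply to both cases.

\begin{lem}\label{l:bloch}
If $\delta=\delta(d,\Lambda)$ is small enough, then the following holds.
\begin{enumerate}
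\item Every $(k,\omega,s)$-wave satisfies $\|\nabla u\|\le C\omega$ and $c\omega\le|k|\le C\omega$. If in addition $|\hat k-e_1|\le\delta$, then $\Im\la u,a_1\nabla_1u\ra\ge c\omega$.
\item The number of $k\in\T^*$ for which a $(k,\omega,s)$-wave exists is at most
\[
C\omega^{d-1}\Big(\frac s\omega+\frac1N\Big)|\T|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
The constants in this proof do not depend on $\delta$. We have $\la\chi_k,\nabla_ju\ra=(e^{ik_j}-1)\la\chi_k,u\ra$ and $|\la\chi_k,u\ra|\ge1/2$. Together with the energy estimate, this gives
\begin{equation}\label{e:energy}
|k|^2\le C\|\nabla u\|^2\le C(\omega^2+s).
\end{equation}
This inequality does not use the restriction $s\le\delta\omega^2$.

Set $F_j=\la\chi_k,a_j\nabla_ju\ra$ and $\sj=\Im F$, so that $|F|\le C\omega$. Testing the equation with $\chi_k$ yields
\[
\sum_j(e^{-ik_j}-1)F_j=\la\chi_k,Hu\ra=\omega^2\la\chi_k,m\chi_k\ra+O(\delta\omega^2).
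\]
The real part of the left side is $k\cdot\sj+O(\omega^3)$. Hence $k\cdot\sj\ge\omega^2/(2\Lambda)$ for small $\delta$, and therefore
\begin{equation}\label{e:flux}
|k|\ge c\omega,\qquad\hat k\cdot\sj\ge c\omega .
\end{equation}
Since $\Im\la u,a_1\nabla_1u\ra=\sj_1+O(\delta\omega)$, part (1) follows.

For part (2), let $u'$ be a $(k',\omega,s)$-wave, with associated vectors $F'$ and $\sj'$. Set $h=k'-k$ and $\theta_h(x)=e^{ih\cdot x}$. Since $m$ commutes with $\theta_h$,
\[
|\la Hu',\theta_hu\ra-\la u',\theta_hHu\ra|\le Cs.
\]
Writing $u^{+j}=u(\cdot+e_j)$, the discrete product rule shows that this difference equals
\[
\sum_j(e^{ih_j}-1)\Big(\la\nabla_ju',a_j\theta_hu^{+j}\ra-\la\bar\theta_h(u')^{+j},a_j\nabla_ju\ra\Big).
\]
We have $\|u^{+j}-\chi_k\|\le\delta+C\omega\le C\delta$, and similarly for $u'$. The expression in parentheses is thus $\overline{F'_j}-F_j+O(\delta\omega)$. Taking real parts and using $|h|\le C\omega$, we get
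\[
|h\cdot(\sj+\sj')|\le Cs+C\delta\omega|h|.
\]
Now let $\Delta=|k'|-|k|$. The vector $h$ differs from each of $\Delta\hat k$ and $\Delta\hat k'$ by at most $C\omega|\hat k-\hat k'|$. By \eqref{e:flux}, we deduce for small $\delta$ that
\begin{equation}\label{e:trans}
\big||k'|-|k|\big|\le C\omega|\hat k-\hat k'|+Cs/\omega .
\end{equation}

Attach to each admissible $k$ the cell $k+\prod_j[-\pi/N_j,\pi/N_j)$, which has volume $(2\pi)^d/|\T|$ and diameter at most $C/N\le C\delta\omega$. If two such cells meet the same ray from the origin, then $|\hat k-\hat k'|\le C/(N\omega)$. By \eqref{e:trans}, the union of the cells meets each ray in a set of diameter at most $C(s/\omega+1/N)$. This union lies in a ball of radius $C\omega$, and part (2) follows by computing its volume in polar coordinates.
\end{proof}

From now on $\delta$ is fixed. Whenever $\bar G(k)\ne0$, we define
\begin{equation}\label{e:uk}
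u_k=\frac{G\chi_k}{\bar G(k)},\qquad\text{so that}\qquad
\E\|u_k-\chi_k\|^2=\frac{V_k}{|\bar G(k)|^2}.
\end{equation}
Since $(H-\omega^2m)G\chi_k=\chi_k+i\eta mG\chi_k$, in every environment we have
\begin{equation}\label{e:res}
\|(H-\omega^2m)u_k\|\le\frac{C_1}{|\bar G(k)|},\qquad C_1=1+\Lambda^2 .
\end{equation}
The next lemma bounds the density of states in terms of the variance.

\begin{lem}\label{l:dos}
For every $t>0$,
\begin{equation}\label{e:dos}
\frac{\omega^4}{|\T|}\sum_{k:\,|\bar G(k)|\le t}\E\|G\chi_k\|^2\le C\Big(\omega^4V+\omega+\omega^{d+2}t+\frac{\omega^{d+3}t^2}N\Big).
\end{equation}
In particular, if $\eta\ge\omega/N$, then
\begin{equation}\label{e:mean}
\E\rho_0\le C\big(\omega^4V+\omega+\omega^{d+2}/\eta\big).
\end{equation}
\end{lem}

\begin{proof}
We have $\E\|G\chi_k\|^2=|\bar G(k)|^2+V_k$. The values of $k$ with $V_k\ge\delta^2|\bar G(k)|^2$ therefore contribute at most $C\omega^4V$. For the other ones, $\E\|G\chi_k\|^2\le2|\bar G(k)|^2$ and $\E\|u_k-\chi_k\|^2\le\delta^2$. We split them according to the size of $|\bar G(k)|$, with threshold $t_0=C_1/(\delta\omega^2)$.

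If $|\bar G(k)|\ge\tau\ge t_0$, then $u_k$ is a $(k,\omega,C_1/\tau)$-wave in the mean. By Lemma~\ref{l:bloch}, there are at most $C(\omega^{d-2}/\tau+\omega^{d-1}/N)|\T|$ such $k$. Multiplying by $\tau^2$ and summing over the values $\tau=2^nt_0\le t$ gives the last two terms of \eqref{e:dos}.

If $|\bar G(k)|<t_0$, then \eqref{e:energy} and \eqref{e:res} give $(\omega+|k|)^2\le C/|\bar G(k)|$. Hence $\omega^4|\bar G(k)|^2\le C\omega/(\omega+|k|)$. As $d\ge2$ and $N\omega\ge1$, the average of this bound over $\T^*$ is at most $C\omega$.

For \eqref{e:mean}, take $t=\Lambda/\eta$. The sum then runs over all $k$, and the left side of \eqref{e:dos} equals $\E\rho_0$ by translation invariance.
\end{proof}

\subsection{Vertical derivatives}

We use the Efron--Stein inequality and its extension to higher moments \cite[Theorem~2]{BBLM}. It states that for every real function $X$ of $\xi=(\xi_y)$ and every $p\ge1$,
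\begin{equation}\label{e:ES}
\|X-\E X\|_{2p}^2\le Cp\,\Big\|\sum_y\E\big[(X-X^y)^2\,\big|\,\xi\big]\Big\|_p .
\end{equation}
We also use the identities
\begin{equation}\label{e:Gg}
G=g+(z+\omega^2)\,gmG=g+(z+\omega^2)\,Gmg,
\end{equation}
where $g$ is as in Proposition~\ref{p:green}.

\begin{lem}\label{l:vert}
For every $p\ge1$, we have
\begin{align}
\omega^4V&\le C\|S_0\|_2^2,\label{e:V}\\
\|\rho_0\|_p&\le2\E\rho_0+Cp\,\big(\omega+\|S_0\|_{2p}\big)^2,\label{e:conc}\\
\|S_0\|_p&\le Cp^C\big(\omega+\|\rho_0\|_{2p}\big).\label{e:grad}
\end{align}
\end{lem}

\begin{proof}
We can write $H-zm=\sum_y\sD_y^*b_y\sD_y$, where $b_y$ is the diagonal matrix with entries $-zm(y)/\omega^2,a_1(y),\dots,a_d(y)$. It is bounded by $2\Lambda$ and depends only on $\xi_y$. The vertical derivative of $G$ is therefore
\[
G-G^y=G^y\sD_y^*\,(b_y^y-b_y)\,\sD_yG.
\]
As $G^y$ is symmetric, $\omega^2\|G^y\sD_y^*\|_\HS^2=S_y^y$. Setting $Y_y=\E[S_y^y\,|\,\xi]$, we obtain
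\begin{equation}\label{e:deriv}
\omega^4\,\E\big[\|(G-G^y)\one_0\|^2\,\big|\,\xi\big]\le C\,K(0,y)\,Y_y .
\end{equation}
The field $Y$ is stationary, and $\|Y_0\|_p\le\|S_0\|_p$. By translation invariance, for every $q\ge0$,
\begin{equation}\label{e:mtp}
\E\sum_yK(0,y)Y_y^q=\E\sum_xK(x,0)Y_0^q=\E[S_0Y_0^q]\le\|S_0\|_{q+1}^{q+1}.
\end{equation}
The Efron--Stein inequality, \eqref{e:deriv} and \eqref{e:mtp} with $q=1$ prove \eqref{e:V}.

We turn to \eqref{e:conc}. Let $r=\sum_yK(0,y)$ and $v=G\one_0$, so that
\[
r\le C\omega^2\la v,(H+\omega^2m)v\ra.
\]
By the first identity in \eqref{e:Gg} and the bound $\|g\|\le\Lambda\omega^{-2}$,
\[
r\le C\omega^2g(0,0)+C\omega^6\la mv,gmv\ra\le C(\omega+\rho_0)\le C(\omega+S_0).
\]
H\"older's inequality gives
\[
\Big(\sum_yK(0,y)Y_y\Big)^p\le\sum_yK(0,y)\,r^{p-1}Y_y^p\le r^{2p}+\sum_yK(0,y)Y_y^{2p-1}.
\]
By \eqref{e:mtp}, it follows that $\|\sum_yK(0,y)Y_y\|_p\le C(\omega+\|S_0\|_{2p})^2$. We now apply \eqref{e:ES} to $X=\rho_0^{1/2}$. Since $|X-X^y|\le\omega^2\|(G-G^y)\one_0\|$, inequality \eqref{e:deriv} yields
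\[
\|X-\E X\|_{2p}^2\le Cp\,(\omega+\|S_0\|_{2p})^2,
\]
which implies \eqref{e:conc}.

Finally, $S_0=\rho_0+\omega^2\sum_j\|G(\one_{e_j}-\one_0)\|^2$. We apply the second identity in \eqref{e:Gg}, the triangle inequality and Proposition~\ref{p:green} to get
\[
\omega\|G(\one_{e_j}-\one_0)\|\le\cY\Big(\omega\|\mathsf w\|+C\sum_x\omega\,\mathsf w(x)\,\rho_x^{1/2}\Big).
\]
Recall that $\omega\|\mathsf w\|\le C\omega^{1/2}$ and $\sum_x\omega\,\mathsf w(x)\le C$. By H\"older's inequality and stationarity, the norm of the right side in $L^{2p}(\P)$ is at most $C\|\cY\|_{4p}(\omega+\|\rho_0\|_{2p})^{1/2}$. This proves \eqref{e:grad}.
\end{proof}

\section{Variance of the Green function}\label{s:var}

\begin{prop}\label{p:var}
There exists $\beta_0=\beta_0(d,\Lambda)\in(0,1]$ such that the following holds. If \eqref{e:stand} is satisfied, $N\omega^{d+1}\le\beta_0$ and $\eta\le\omega/N$, then
\[
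\omega^4V\le C\Big(\frac\omega{N\eta}\Big)^4\big(\omega+N\omega^{d+1}\big)^2 .
\]
\end{prop}

\begin{proof}
By \eqref{e:V}, \eqref{e:mono} and \eqref{e:grad}, it suffices to show that
\begin{equation}\label{e:goal}
\|\rho_0(\omega/N)\|_4\le C(\omega+N\omega^{d+1}).
\end{equation}
Set $b(\eta)=\omega+\omega^{d+2}/\eta$. Combining \eqref{e:mean} with the three estimates of Lemma~\ref{l:vert}, we find a constant $C_0\ge1$ such that for $\omega/N\le\eta\le\omega^2$ and $p\ge1$,
\begin{equation}\label{e:rec}
\|\rho_0(\eta)\|_p\le C_0\,b(\eta)+C_0\,p^{C_0}\big(\omega+\|\rho_0(\eta)\|_{4p}\big)^2 .
\end{equation}
At $\eta=\omega^2$, we have $|\lambda-z|\ge c(\lambda+\omega^2)$ for all $\lambda\ge0$. By \eqref{e:spec} and Proposition~\ref{p:green}, enlarging $C_0$ if necessary, we get the deterministic bound
\begin{equation}\label{e:base}
\rho_0(\omega^2)\le C\omega^2g(0,0)\le C_0\,\omega .
\end{equation}

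Each use of \eqref{e:rec} loses stochastic integrability. We compensate by asking for more moments when $\eta$ is larger, since $b(\eta)$ is then smaller. Let
\[
Q=4^{dC_0},\qquad\eta_j=\min(Q^j\omega/N,\ \omega^2),\qquad p_j=4^{j+1},\qquad b_j=b(\eta_j),
\]
and let $j_*$ be the first index such that $\eta_{j_*}=\omega^2$. For $j<j_*$, the number $\omega^{d+2}/\eta_j$ is at least $\omega^d$ and at most $\beta_0Q^{-j}$. Hence $b_j\le2(\beta_0Q^{-j})^{1/d}$, and
\begin{equation}\label{e:small}
p_j^{C_0}\,b_j\le2\cdot4^{C_0}\beta_0^{1/d}\qquad(0\le j<j_*).
\end{equation}

We show by descending induction on $j$ that
\begin{equation}\label{e:ind}
\|\rho_0(\eta_j)\|_{p_j}\le2C_0\,b_j .
\end{equation}
For $j=j_*$, this follows from \eqref{e:base}. Assume that it holds for $j+1$. By \eqref{e:mono} and $b_{j+1}\le b_j$,
\[
\omega+\|\rho_0(\eta_j)\|_{4p_j}\le\omega+CQ^2\|\rho_0(\eta_{j+1})\|_{p_{j+1}}\le C_2\,b_j,
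\]
where $C_2$ depends only on $(d,\Lambda)$. Then \eqref{e:rec} and \eqref{e:small} give
\[
\|\rho_0(\eta_j)\|_{p_j}\le C_0\,b_j\big(1+2\cdot4^{C_0}C_2^2\,\beta_0^{1/d}\big).
\]
This is at most $2C_0b_j$ if $\beta_0$ is small enough, independently of $j$. The case $j=0$ of \eqref{e:ind} is \eqref{e:goal}.
\end{proof}

\section{Construction of a ballistic family}\label{s:waves}

This section is devoted to the proof of Proposition~\ref{p:waves}. We use three parameters, chosen in the following order: a large $M=M(d,\Lambda)$, a small $\theta>0$ depending also on $\vartheta$, and a small $\beta>0$ depending also on $\alpha$. We then take $N$ large. Set
\[
\eps=(\beta/N)^{\frac1{d+1}},\qquad\eta=\theta\eps/N,
\]
so that $\eps\to0$ and $N\eps\to\infty$ as $N\to\infty$, and $\eta/\eps^{d+2}=\theta/\beta$. Define
\begin{align*}
\cK&=\{k\in\T^*:\ 0<|k|\le\eps,\ |\hat k-e_1|\le\delta\},\\
\cI&=\{\omega>0:\ \omega^2\in\eta\Z\cap[\eps^2/M,M\eps^2]\}.
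\end{align*}
For large $N$, we have $|\cK|\ge c\eps^d|\T|$ and $|\cI|\le M\eps^2/\eta$. We add a subscript $\omega$ to the objects of Section~\ref{s:ingr} at energy $\omega^2+i\eta$.

\subsection*{Step 1: spectral mass}

We claim that for a suitable $M$ and large $N$, in every environment,
\begin{equation}\label{e:mass}
\sum_{\omega\in\cI}\sum_{k\in\cK}\|G_\omega\chi_k\|^2\ge c\,\eta^{-2}\eps^d|\T|.
\end{equation}
Each $\lambda_\nu\in[\eps^2/M,M\eps^2]$ is within distance $\eta$ of $\omega^2$ for some $\omega\in\cI$. By \eqref{e:spec}, it is enough to show that
\begin{equation}\label{e:mass2}
\sum_{k\in\cK}\ \sum_{\eps^2/M\le\lambda_\nu\le M\eps^2}|\la\psi_\nu,\chi_k\ra|^2\ge c|\cK|.
\end{equation}
For $k\in\cK$, we have
\[
1=\sum_\nu\la\chi_k,\psi_\nu\ra\la\psi_\nu,m\chi_k\ra,\qquad
\sum_\nu\lambda_\nu|\la\psi_\nu,m\chi_k\ra|^2=\la\chi_k,H\chi_k\ra\le\Lambda\eps^2 .
\]
The sequences $\la\psi_\nu,\chi_k\ra$ and $\la\psi_\nu,m\chi_k\ra$ both have squared $\ell^2$ norm at most $\Lambda$. The terms with $\lambda_\nu>M\eps^2$ thus contribute at most $\Lambda M^{-1/2}$ to the first sum. For $M\ge4\Lambda^2$, the Cauchy--Schwarz inequality gives
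\[
\sum_{\lambda_\nu\le M\eps^2}|\la\psi_\nu,\chi_k\ra|^2\ge\frac1{4\Lambda}.
\]
On the other hand, $\sum_k|\la\psi_\nu,\chi_k\ra|^2\le\Lambda$ for each $\nu$. Comparing with the Laplacian by the min-max principle, there are at most $CM^{-d/2}\eps^d|\T|$ eigenvalues below $\eps^2/M$ when $N$ is large. Taking $M$ large enough proves \eqref{e:mass2}. From now on $M$ is fixed, so every $\omega\in\cI$ is comparable to $\eps$.

\subsection*{Step 2: resonant pairs}

Let $\theta\le M^{-1/2}$, let $\beta$ be small, and let $N$ be large, so that in particular $\eps\le\beta^2$. Proposition~\ref{p:var} then applies to every $\omega\in\cI$, and gives
\begin{equation}\label{e:Vfinal}
V_\omega\le C\theta^{-4}\beta^2\eps^{-4}.
\end{equation}
Define the deterministic set
\[
\cP=\{(k,\omega)\in\cK\times\cI:\ |\bar G_\omega(k)|>\theta^{2/3}/\eta\}.
\]
We apply \eqref{e:dos} with $t=\theta^{2/3}/\eta$ and sum over $\omega\in\cI$. Using \eqref{e:Vfinal}, we find
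\[
\sum_{(k,\omega)\in(\cK\times\cI)\setminus\cP}\E\|G_\omega\chi_k\|^2
\le C\eta^{-2}\eps^d|\T|\Big(\frac\theta\beta\big(\theta^{-4}\beta^2+\eps\big)+\theta^{2/3}+\theta^{1/3}\Big).
\]
If $\theta$ and then $\beta$ are small enough, this is less than half of the right side of \eqref{e:mass}. Since $\|G_\omega\chi_k\|\le\Lambda/\eta$, we conclude that
\begin{equation}\label{e:P}
|\cP|\ge c\,\eps^d|\T|.
\end{equation}

For $(k,\omega)\in\cP$, let $u_{k,\omega}$ be given by \eqref{e:uk}, and let $\Psi_{k,\omega}$ be its state \eqref{e:state}. By \eqref{e:res},
\[
\|(H-\omega^2m)u_{k,\omega}\|\le C\theta^{1/3}\omega/N.
\]
We now fix $\theta$ so small that also $C\theta^{1/3}\le\vartheta$. Then (B2) holds for all pairs in $\cP$, in every environment. In the rest of the proof, $C_\theta$ denotes constants that may depend on $\theta$, but not on $\beta$ or $N$.

\subsection*{Step 3: most resonant pairs are waves}

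Call a pair in $\cP$ \emph{good} if $\|u_{k,\omega}-\chi_k\|\le\delta$. By \eqref{e:uk} and \eqref{e:Vfinal}, the expected number of pairs that are not good is at most
\[
\delta^{-2}\theta^{-4/3}\eta^2\,|\T|\sum_{\omega\in\cI}V_\omega\le C_\theta\,\eta\,\eps^{-2}\beta^2|\T|\le C_\theta\,\beta\,\eps^d|\T|.
\]
By \eqref{e:P} and Markov's inequality, we can fix $\beta$ so that, with probability at least $1-\alpha/2$, at least half of the pairs are good.

For large $N$, we have $\vartheta\omega/N\le\delta\omega^2$. A good pair then defines a $(k,\omega,\delta\omega^2)$-wave with $|\hat k-e_1|\le\delta$. By Lemma~\ref{l:bloch}, it satisfies (B1) with a constant $A=A(d,\Lambda)$.

\subsection*{Step 4: almost orthogonality and boundary values}

Given scalars $(c_{k,\omega})$ indexed by $\cP$, write
\[
v=\sum_\cP c_{k,\omega}u_{k,\omega}=\sum_{\omega\in\cI}G_\omega f_\omega,\qquad
f_\omega=\sum_{k:\,(k,\omega)\in\cP}\frac{c_{k,\omega}}{\bar G_\omega(k)}\,\chi_k .
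\]
Then $\sum_\omega\|f_\omega\|^2\le C_\theta\eta^2\sum|c_{k,\omega}|^2$. The numbers $\omega^2$ are $\eta$-separated and at most $M\eps^2$, so
\[
\sup_{\lambda\ge0}\ \sum_{\omega\in\cI}\frac{\lambda+\eps^2}{(\lambda-\omega^2)^2+\eta^2}\le C\eps^2\eta^{-2}.
\]
By \eqref{e:spec} and the Cauchy--Schwarz inequality in $\omega$, it follows that
\[
\la v,(H+\eps^2m)v\ra\le C_\theta\,\eps^2\sum|c_{k,\omega}|^2 .
\]
We apply this bound to the coefficients $c_{k,\omega}/\omega$ and to the coefficients $c_{k,\omega}$, for the two components of the states. This proves (B3), with constant $C_\theta$, for the whole family indexed by $\cP$.

In particular $\|\Psi_{k,\omega}\|^2\le C_\theta$. By translation invariance, $\E|\Psi_{k,\omega}(x)|^2$ does not depend on $x$. Hence
\[
\E\sum_\cP\sum_{x\in\sL\cup\sR}|\Psi_{k,\omega}(x)|^2\le C_\theta|\cP|/N_1 .
\]
With probability at least $1-\alpha/2$, the sum is at most $2/\alpha$ times this bound.

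On the intersection of this event with that of Step~3, the good pairs form an $(N,A,\vartheta,B)$-ballistic family with $B=C_\theta(1+\alpha^{-1})$. Its size is at least $|\cP|/2\ge c\beta^{d/(d+1)}N^{-d/(d+1)}|\T|$. This proves Proposition~\ref{p:waves}.\qed

\section{From ballistic families to conductivity}\label{s:det}

We now prove Proposition~\ref{p:det}. For a member $(\omega,u)$ of the family, set $f=(H-\omega^2m)u$. The definitions of $\cA$ and of the state $\Psi$ give
\begin{equation}\label{e:quasi}
\cA\Psi=-i\omega\Psi-\hat f,\qquad\hat f=(0,\omega^{-1}m^{-1/2}f),\qquad\|\hat f\|\le\sqrt\Lambda\,\vartheta/N .
\end{equation}
By (B3), the map $(c_l)\mapsto\sum c_l\Psi_l$ has norm at most $\sqrt B$. Hence, for every operator $Z$,
\begin{equation}\label{e:bessel}
\sum_l\|Z\Psi_l\|^2\le B\|Z\|_\HS^2 .
\end{equation}

\subsection{The steady current}

Assume that $N_1=N$. We first bound from below the flux of $u$ through the deleted edges. For $1\le j\le N$, let
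\[
\phi_j=\Im\sum_{x:\,x_1=j}\bar u(x)\,a_1(x)\nabla_1u(x).
\]
Replacing $\bar u(x)$ by $\bar u(x+e_1)$ does not change this quantity. Testing the equation with $u\one_{\{1\le x_1\le j\}}$ and taking imaginary parts, we find $|\phi_N-\phi_j|\le\|u\|\,\|f\|$. Moreover $\sum_j\phi_j\ge\omega/A$ and $\|u\|\le\sqrt\Lambda A$ by (B1). Therefore
\begin{equation}\label{e:cut}
\frac{\phi_N}\omega\ge\frac1N\Big(\frac1A-\sqrt\Lambda A\vartheta\Big).
\end{equation}

Let $\Psi^0$ be the restriction of $\Psi$ to the slab, which belongs to the complexification of $\cE_0$. By \eqref{e:quasi},
\[
\cA_0\Psi^0=-i\omega\Psi^0-\hat f+\hat\tau,\qquad\hat\tau=\big(0,\ \omega^{-1}m^{-1/2}(H-H_0)u\big).
\]
The function $(H-H_0)u$ is supported on the two faces. For $x\in\sR$, it equals $-a_1(x)\nabla_1u(x)$ at $x$, and $a_1(x)\nabla_1u(x)$ at $x+e_1\in\sL$. It follows that
\begin{equation}\label{e:tau}
-\Re\la\hat\tau,\Pi_\sL\Psi^0\ra=\frac{\phi_N}\omega,\qquad
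\|\hat\tau+\Gamma\Psi^0\|^2\le C(1+\gamma^2)\sum_{x\in\sL\cup\sR}|\Psi(x)|^2 .
\end{equation}
Define $Z=\Pi_\sL(\Sigma-1)+\Pi_\sR\Sigma$. By \eqref{e:entropy}, this operator is small when the conductance is small:
\begin{equation}\label{e:Z}
\|Z\|_\HS^2\le\Lambda\gamma^{-1}\sK .
\end{equation}

We evaluate the quadratic forms of both sides of \eqref{e:lyap} at $\Psi^0$. Since $\cA_0$ is antisymmetric and $\la\Psi^0,\Sigma\Psi^0\ra$ is real, the left side gives
\[
-2\Re\la\cA_0\Psi^0,\Sigma\Psi^0\ra=2\Re\la\hat f,\Sigma\Psi^0\ra-2\Re\la\hat\tau,(Z+\Pi_\sL)\Psi^0\ra .
\]
The right side gives $2\Re\la\Gamma\Psi^0,Z\Psi^0\ra$. By \eqref{e:tau}, we arrive at the identity
\begin{equation}\label{e:key}
\frac{\phi_N}\omega=\Re\la\hat\tau+\Gamma\Psi^0,Z\Psi^0\ra-\Re\la\hat f,\Sigma\Psi^0\ra .
\end{equation}
As $0\le\Sigma\le1$, the last term is at most $\sqrt\Lambda A\vartheta/N$ in absolute value. If $4\sqrt\Lambda A^2\vartheta\le1$, then \eqref{e:cut} and \eqref{e:key} yield
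\[
\frac1{2AN}\le\|\hat\tau+\Gamma\Psi^0\|\,\|Z\Psi^0\| .
\]
We sum over the family and apply the Cauchy--Schwarz inequality. The first factor is controlled by \eqref{e:tau} and (B4). The second one is controlled by \eqref{e:Z} and \eqref{e:bessel}, which remains valid for the restricted states. This gives
\[
\frac n{2AN}\le\Big(C(1+\gamma^2)\frac{Bn}N\Big)^{1/2}\big(B\Lambda\gamma^{-1}\sK\big)^{1/2}.
\]
Thus $\sK\ge c'n/N$. Since $|\sL|=|\T|/N$, we conclude that $\kappa=N^2\sK/|\T|\ge c'nN/|\T|$.

\subsection{The Green--Kubo conductivity}

Under the Gibbs measure, $w$ is a standard Gaussian vector in $\cE$. We have $\mathcal J=\la w,\sJ w\ra$ for a symmetric operator $\sJ$ on $\cE$ with $\|\sJ\|\le C$. The variance of a Gaussian quadratic form is twice its squared Hilbert--Schmidt norm, so
\[
\kappa_\GK(N)=\frac{\|\sJ_N\|_\HS^2}{N|\T|},\qquad\text{where }\sJ_N=\int_0^Ne^{-s\cA}\,\sJ\,e^{s\cA}\,ds .
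\]
Inserting \eqref{e:state} in the definition of $\mathcal J$ and using (B1), we find
\[
\la\Psi,\sJ\Psi\ra=\omega^{-1}\Im\la u,a_1\nabla_1u\ra\ge1/A.
\]
By \eqref{e:quasi} and Duhamel's formula, $\|e^{s\cA}\Psi-e^{-i\omega s}\Psi\|\le\sqrt\Lambda\,\vartheta$ for $0\le s\le N$. If $\vartheta$ is small enough in terms of $(d,\Lambda,A)$, it follows that $\la\Psi,\sJ_N\Psi\ra\ge N/(2A)$. Hence $\|\sJ_N\Psi\|\ge N/(2A^2)$. By \eqref{e:bessel},
\[
\|\sJ_N\|_\HS^2\ge\frac{nN^2}{4A^4B},
\]
and the proof of Proposition~\ref{p:det} is complete.\qed

\appendix

\section{Technical lemmas}

We derive Proposition~\ref{p:green} from two known results on $\Z^d$. We write $|x|_*=1+|x|$, denote by $B_R$ the discrete ball of radius $R$ centered at the origin, and denote by $\|u\|_R$ the root mean square of $u$ over $B_R$.

The first result is deterministic. For arbitrary conductances in $[\Lambda^{-1},\Lambda]$, the heat kernel satisfies \cite{CKS,SZ}
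\begin{equation}\label{e:heat}
e^{-tH}(x,y)\le C(1+t)^{-d/2}\exp\Big(-\frac{|x-y|}{C\sqrt{1+t}}\Big).
\end{equation}

The second one is the large-scale Lipschitz estimate, which originates in \cite{AS}. We use the version for i.i.d.\ conductances in \cite[Theorem~2]{AD}, in degree zero and with all edges open. There is a random variable $\cX\ge2$ with $\E\exp(\cX^c/C)\le2$ such that, if $R\ge2\cX$ and $Hu=0$ in $B_R$, then
\begin{equation}\label{e:AD}
\inf_{b\in\mathbb R}\|u-b\|_\cX\le C\,\frac\cX R\,\|u\|_R .
\end{equation}

\begin{lem}[Lipschitz estimate with a source]\label{l:lip}
Let $\cY_0=\cX^{1+d/2}$. For every $R\ge2$ and every function $u$,
\[
|\nabla u(0)|\le C\cY_0\Big(R^{-1}\sup_{B_R}|u|+R\sup_{B_R}|Hu|\Big).
\]
\end{lem}

\begin{proof}
If $Hu=0$ in $B_R$, then $|\nabla u(0)|\le C\cY_0R^{-1}\|u\|_R$. This follows from \eqref{e:AD} if $R\ge2\cX$, and from $|\nabla u(0)|\le CR^{d/2}\|u\|_R$ otherwise.

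In general, let $R_j=2^{-j}R$ for $0\le j\le j_*$, where $2\le R_{j_*}<4$. Let $v_j$ solve $Hv_j=Hu$ in $B_{R_j}$ and vanish outside. The energy estimate and Poincar\'e's inequality give $\|v_j\|_{R_j}\le CR_j^2\sup_{B_R}|Hu|$. Write
\[
u=(u-v_0)+\sum_{j<j_*}(v_j-v_{j+1})+v_{j_*}.
\]
We apply the first case to $u-v_0$ in $B_R$ and to $v_j-v_{j+1}$ in $B_{R_{j+1}}$, and bound $\nabla v_{j_*}(0)$ directly. Summing over $j$ gives the result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:green}]
By the maximum principle, $g$ is bounded entrywise by $(H+\omega^2/\Lambda)^{-1}$. For every $s>0$, we have $e^{-\omega^2t/\Lambda}\le C_s(\omega^2(1+t))^{-s/2}$. Integrating \eqref{e:heat} in time therefore gives, on $\Z^d$,
\begin{equation}\label{e:g}
0\le g(x,y)\le C_s\,|x-y|_*^{2-d}\,\big(\omega|x-y|_*\big)^{-s}\qquad\text{for every }s>0 .
\end{equation}
The Green function of the torus is obtained by summing that of the periodized medium over the images of $y$. Since $N\omega\ge1$, a ball of radius $r$ contains at most $C(1+\omega r)^d$ images. This factor is absorbed by increasing $s$, so \eqref{e:g} also holds on $\T$ with the torus distance. Taking $s=1$ gives $g(0,0)\le C/\omega$.

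The ball of radius $2/\omega$ embeds in $\T$. Extending its conductances to an i.i.d.\ field on $\Z^d$, we may use Lemma~\ref{l:lip} for $R\le1/\omega$. For $|x|\ge8$, we apply it to $u=g(x,\cdot)$ with $R=\min(|x|/4,1/\omega)$, noting that $Hu=-\omega^2mu$ in $B_R$. The result is
\[
|g(x,e_j)-g(x,0)|\le C_s\,\cY_0\,|x|_*^{1-d}\,(1+\omega|x|_*)\,(\omega|x|_*)^{-s}.
\]
For $|x|<8$, the same bound follows directly from \eqref{e:g}. We choose $s=1/4$ if $\omega|x|_*\le1$ and $s=3$ otherwise, and set
\[
\mathsf w(x)=C|x|_*^{1-d}\min\big\{(\omega|x|_*)^{-1/4},(\omega|x|_*)^{-2}\big\}.
\]
Then $\sum_x\mathsf w(x)\le C/\omega$ and, since $d\ge2$, $\sum_x\mathsf w(x)^2\le C\omega^{-1/2}$. Finally, let $\cY$ be the smallest number at least one such that $|g(x,e_j)-g(x,0)|\le\cY\mathsf w(x)$ for all $x$ and $j$. Then $\cY\le\cY_0$, and the bound on $\cX$ gives $\|\cY\|_p\le Cp^C$.
\end{proof}

\end{document}
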